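\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Poi}{Poi}

\title{Local Minimax Rates are Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a distribution $\mu$ on $\{0,1\}^\N$, the $\ell_\infty$ error of the empirical mean may fail to decay even when the Gaussian approximation predicts the rate $n^{-1/2}$. We show that for optimal estimators the Gaussian prediction is locally correct. Take \emph{any} family of distributions whose densities with respect to $\mu$ are bounded above and below. Then $n$ iid draws and Gaussian white noise of level $n^{-1/2}$ give the same minimax risk, up to factors of $\log n$ and a polynomially small additive term. This holds for the mean in $\ell_\infty$, and in fact for every parameter under every bounded separable metric. There is no assumption on dimension, entropy, smoothness or convexity. For quadratic loss the logarithms disappear, and the constant in the sample size tends to $1$ as the neighborhood shrinks. In this generality, no comparison in Le Cam's sense is possible.

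For families of product measures, we show that a dimension-free comparison of quadratic risks holds exactly under the local Glivenko-Cantelli condition of Cohen and Kontorovich. Our main tool is an inequality showing that the ``less noisy'' order of information theory controls minimax risks in arbitrary metrics.
\end{abstract}

\section{Introduction}

Let $\mu$ be a distribution on $\{0,1\}^\N$ with mean $p\in[0,1]^\N$, and let $\hat p_n$ be the empirical mean of $n$ iid draws. \citet{CK23} began the dimension-free study of $\Delta_n(\mu)=\E\nrm{\hat p_n-p}_\infty$. For a product measure with $\frac12\ge p(j)\downarrow0$, they identified two functionals,
\[
S(p)=\sup_{j}p(j)\log(j+1),\qquad T(p)=\sup_j\frac{\log(j+1)}{\log(1/p(j))}.
\]
If the coordinates of $\hat p_n-p$ were Gaussian, the error would be of order $\sqrt{S(p)/n}$. This is the true asymptotic order when $T(p)<\infty$, and otherwise $\Delta_n$ does not tend to $0$. For $p(j)=1/\log(j+7)$, for example, the Gaussian prediction is $n^{-1/2}$ and yet the empirical mean is inconsistent. For correlated coordinates, the covariances do not even determine whether $\Delta_n\to0$ \citep{BCK24}.

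These results concern one estimator. The underlying statistical question, taken up by \citet{CKW25} and \citet{DDH25}, is how well the mean can be estimated by \emph{any} method when the distribution is known to lie in a family $\cP$. We ask whether the Gaussian approximation answers this question correctly, with constants that depend on neither the dimension nor the complexity of $\cP$.

We fix $\mu$ and let $\cP$ be an arbitrary family of probability measures that is local to $\mu$, in the sense that
\begin{equation}\label{eq:local}
a\le\frac{d\nu}{d\mu}\le b,\qquad\nu\in\cP,
\end{equation}
for some $0<a\le1\le b<\infty$. The unknown $\nu\in\cP$ is observed in one of two ways. In the sampling experiment $\sS_n$ we see $n$ iid draws from $\nu$. In the Gaussian experiment $\sG_t$ we see
\begin{equation}\label{eq:gauss}
Y(u)=\int u\,d\nu+\frac1{\sqrt t}\,W(u),\qquad u\in L_2(\mu),
\end{equation}
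where $W$ is the centered Gaussian process with $\E W(u)W(v)=\int uv\,d\mu$. In an orthonormal basis of $L_2(\mu)$, this is the Gaussian sequence model.

Classical asymptotic theory identifies $\sS_n$ with $\sG_n$ on shrinking neighborhoods, provided that $\cP$ is low-dimensional or consists of smooth densities. It does so by converting the data of one experiment into the data of the other. In our setting no such conversion exists (Section~\ref{sec:disc}). We prove that the two experiments nevertheless have the same minimax rates.

\paragraph{Notation.}
Logarithms are natural, and $\nu(u)=\int u\,d\nu$. We write $D$ for the Kullback-Leibler divergence, $I$ for mutual information, and $h^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. All sample spaces are standard Borel, and $\{0,1\}^\N$ may be replaced by any such space.

An \emph{experiment} is a family $\sA=(A_\theta)_{\theta\in\Theta}$ of probability measures dominated by a single probability measure. For $\sS_n$ and $\sG_t$ the parameter set is $\Theta=\cP$. In $\sA\otimes\sB$ one sees independent observations from $A_\theta$ and $B_\theta$, and $\sA^n$ is the $n$-fold product. A \emph{prior} $\pi$ on $\Theta$ always has finite support, and $A_\pi=\sum_\theta\pi(\theta)A_\theta$. The \emph{capacity} of $\sA$ is $\kappa(\sA)=\sup_\pi I(\theta;X)$, where $\theta\sim\pi$ and $X\sim A_\theta$. It is at most $\sup_\theta D(A_\theta\Vert Q)$ for any probability measure $Q$.

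A \emph{target} is an arbitrary map $p:\Theta\to[0,1]^\N$. A \emph{Hilbert target} is an arbitrary map $\varphi:\Theta\to\ell_2$ whose range has diameter at most $1$. The corresponding minimax risks are
\[
R(\sA)=\inf_{\hat p}\sup_{\theta}\E_\theta\nrm{\hat p-p(\theta)}_\infty,\qquad
V(\sA)=\inf_{\hat\varphi}\sup_{\theta}\E_\theta\nrm{\hat\varphi-\varphi(\theta)}_2^2 .
\]
Estimators may be randomized. We may take their values in $[0,1]^\N$ and in the closed convex hull of $\varphi(\Theta)$, respectively, so that both losses are at most $1$. Our leading example of a target is the mean, $p(\nu)=\E_{X\sim\nu}X$. Since every separable metric space of diameter at most $1$ embeds isometrically in $([0,1]^\N,\nrm{\cdot}_\infty)$, the definition of $R$ covers all bounded separable metric losses.

\section{Main results}

Our first result transfers upper and lower bounds between the two experiments.

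\begin{theorem}[Gaussian universality]\label{thm:main}
For every $\mu$, every family $\cP$ satisfying \eqref{eq:local}, every target, and all $n,r\in\N$,
\begin{align*}
R(\sS_{2rn})&\le4r\,R(\sG_{n/b})+2\sqrt{n2^{-r}},\\
R(\sG_{rn/a})&\le4r\,R(\sS_n)+\sqrt{n2^{-r}\log b}.
\end{align*}
Moreover, $R(\sS_n)\to0$ if and only if $R(\sG_n)\to0$. The first inequality does not require the lower bound in \eqref{eq:local}.
\end{theorem}

Taking $r$ to be a large multiple of $\log n$ makes the additive terms smaller than any prescribed power of $1/n$. In particular, for every $\alpha>0$,
\[
R(\sS_n)=n^{-\alpha+o(1)}\quad\Longleftrightarrow\quad R(\sG_n)=n^{-\alpha+o(1)}.
\]
The family may be non-convex, infinite-dimensional and not totally bounded, and the target may be nonlinear and discontinuous. For quadratic loss the comparison is much tighter.

\begin{theorem}[Sharp comparison for quadratic loss]\label{thm:quad}
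For every $\mu$, every family $\cP$ satisfying \eqref{eq:local}, every Hilbert target, and all $n\in\N$ and $\eta\in(0,1)$,
\[
V(\sG_{n/a})\;\le\;V(\sS_n)\;\le\;V(\sG_{(1-\eta)n/b})+e^{-\eta^2n/2}.
\]
\end{theorem}

Suppose that $\cP$ varies with $n$ and that $a,b\to1$, however slowly. Then $n$ draws are worth $(1+o(1))n$ units of Gaussian signal-to-noise ratio, simultaneously for all Hilbert targets. The left inequality is a finite-sample form of the local asymptotic minimax bound for quadratic loss, with no remainder term and no differentiability assumption.

Both theorems rest on the following order. We write $\sA\preceq\sB$, and say that $\sB$ is \emph{less noisy} than $\sA$, if
\begin{equation}\label{eq:order}
\E\Var\bigl(g(\theta)\mid Y\bigr)\le\E\Var\bigl(g(\theta)\mid X\bigr)
\end{equation}
for every prior $\pi$ and every $g:\Theta\to\R$, where $\theta\sim\pi$, $X\sim A_\theta$ and $Y\sim B_\theta$. This is an equivalent form of the order of \citet{KM77}. It concerns one real-valued function at a time, so combining it with a union bound would cost a factor $\log d$ for $d$ coordinates. The next inequality has no such factor, and should be useful elsewhere.

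\begin{lemma}[The less noisy order controls every metric]\label{lem:key}
If $\sA\preceq\sB$, then for every target and all $r,m\in\N$,
\[
R(\sB^{rm})\le2(r+1)\,R(\sA)+\sqrt{\frac{\kappa(\sA)}{2(m+1)^r}} .
\]
\end{lemma}

Without \eqref{eq:local} there need not be a Gaussian model to compare with, but an invariance principle remains. For models of finite capacity, minimax rates depend, up to logarithms, only on the bi-Lipschitz class of the Hellinger metric on mixtures of \emph{single} observations.

\begin{theorem}[Invariance]\label{thm:inv}
Let $\sA,\sB$ be experiments with a common parameter set, and let $\beta\in\N$. Suppose that $h^2(A_\pi,A_{\pi'})\le\beta\,h^2(B_\pi,B_{\pi'})$ for all priors $\pi,\pi'$. Then, for all targets and Hilbert targets and all $n,r\in\N$,
\begin{align*}
V(\sB^{4\beta n})&\le V(\sA^n)+2e^{-n/4},\\
R(\sB^{4\beta rn})&\le4r\bigl(R(\sA^n)+2e^{-n/4}\bigr)+\sqrt{\kappa(\sA)\,n2^{-r}} .
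\end{align*}
\end{theorem}

Finally, we return to product measures. Fix a positive sequence $\frac12\ge q(j)\downarrow0$. For $d\in\N$, consider an arbitrary set of means
\begin{equation}\label{eq:box}
\Theta\subseteq\prod_{j=1}^d\bigl[q(j)/2,\,q(j)\bigr].
\end{equation}
In $\sS^q_n$ we observe $n$ iid draws from the product measure on $\{0,1\}^d$ with mean $\theta\in\Theta$. In $\sG^q_t$ we observe independent variables $Y(j)\sim N(\theta(j),q(j)/t)$, $j\le d$. These families need not satisfy \eqref{eq:local} uniformly in $d$, and the functional $T$ decides whether they admit a dimension-free comparison.

\begin{theorem}[Product measures]\label{thm:prod}
For every $d$, every $\Theta$ as in \eqref{eq:box}, every Hilbert target and every $n\in\N$,
\[
V(\sG^q_{4n})\;\le\;V(\sS^q_n)\;\le\;V(\sG^q_{n/25})+2\sum_{j\in\N}q(j)^{n/2}.
\]
If $T(q)<\infty$, the last term is at most $2^{1-n/4}$ for $n\ge8T(q)$. If $T(q)=\infty$, then for all $n\in\N$ and $t,\eps>0$ there are $d$, $\Theta$ and a Hilbert target with $V(\sG^q_t)\le\eps$ and $V(\sS^q_n)\ge1/5$.
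\end{theorem}

\paragraph{Remark.}
We do not know whether the logarithms in Theorem~\ref{thm:main} are necessary. They are not needed when the loss is of negative type, that is, when $\nrm{p(\theta)-p(\theta')}_\infty=\nrm{\varphi(\theta)-\varphi(\theta')}_2^2$ for some $\varphi$. Examples are total variation, the Hellinger distance, the $\ell_s$ norms with $1\le s\le2$, and the $0$--$1$ loss of any testing problem. To see this, let $\theta'$ be a draw from the posterior. Then $\E\nrm{p(\theta)-p(\theta')}_\infty$ is twice the quadratic Bayes risk. By the triangle inequality, it also lies between the $\ell_\infty$ Bayes risk and twice that risk. Hence $V\le R\le2V$ by Lemma~\ref{lem:minimax}, and Theorem~\ref{thm:quad} applies.

\section{Discussion and comparisons with known results}\label{sec:disc}

\paragraph{Discussion.}
The experiment $\sG_t$ is determined by the pairwise inner products of the densities $d\nu/d\mu$ in $L_2(\mu)$. Thus, for a given target, second-order information about a local family determines its minimax rate up to logarithms. Every upper or lower bound proved in the Gaussian model over such a family yields a bound for iid sampling, whatever the method of proof.

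It is essential that the task be to estimate a parameter. Let $\mu$ be uniform on $\{1,\dots,d\}\times\{\pm1\}$, and put $\nu_\sigma(i,y)=(1+y\sigma_i/2)/(2d)$ for $\sigma\in\{\pm1\}^d$. Consider the task of naming some pair $(i,y)$ with $y=\sigma_i$. Reporting a single draw succeeds with probability $3/4$. The Gaussian experiment amounts to observing $\frac12\sqrt{t/d}\,\sigma_i+Z_i$ with standard normal $Z_i$. Under the uniform prior, for fixed $t$ and $d\to\infty$, all the posterior log-odds are $O(\sqrt{t\log(d)/d})$ in probability, so the best success probability tends to $1/2$. Therefore no $\sG_t$ can approximately simulate even one draw, uniformly in $d$.

The proof of Lemma~\ref{lem:key} simulates no data. It starts from an accurate guess that is allowed to look at $\theta$, and moves this guess by posterior resampling under $\sA$. Each move adds at most $2R(\sA)$ to the error, by the triangle inequality. With the help of one more observation from $\sB$, each move also halves the information about $\theta$ that the guess uses beyond the data. After $O(\log\kappa)$ moves the guess is essentially an estimator. The estimator obtained in this way is not claimed to be efficiently computable.

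\paragraph{Comparisons.}
\citet{BV24} found the exact order of $\Delta_n$ for product measures. \citet{CKW25} showed that the empirical mean is minimax over a class of families of product measures, and \citet{DDH25} studied consistent estimation over general families. Estimators whose uniform error is of the order of the Gaussian width were constructed by \citet{BM25}, under moment assumptions and given approximate $L_2$ distances. The Gaussian width is the risk of one particular estimator in $\sG_n$, and it may be infinite while $R(\sG_n)$ is small.

Gaussian approximation of experiments goes back to \citet{Hajek72} and \citet{LeCam86}. \citet{Nussbaum96} proved that density estimation is asymptotically equivalent to white noise for H\"older smoothness above $1/2$; see also \citet{BCLZ04}. Equivalence fails at smoothness $1/2$ \citep{BZ98}. For $d$ categories, the bound of \citet{Carter02} on the Le Cam distance is of order $d\log(d)/\sqrt n$. Where it holds, equivalence is a stronger conclusion than ours, since it covers all bounded decision problems. Theorems~\ref{thm:main} and~\ref{thm:quad} hold at every sample size, with no restriction on smoothness or dimension.

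For particular losses, the two rates are known to agree because the same formula describes both. This is so for $L_2$ loss under entropy or convexity conditions \citep{YB99,Neykov22,SN22}, and for one linear functional over a convex class \citep{DL91,PW19}. Our argument requires no formula for either risk.

Several ingredients are borrowed. The equivalent forms and the tensorization of the less noisy order are known \citep{KM77,vD97,MP18}, and we reprove what we use in Lemma~\ref{lem:basic}. The exponential statistics in Lemma~\ref{lem:sandwich} are the usual ones from the Fock space description of Gaussian and Poisson processes \citep{LP11}. Choosing a good time by the chain rule is the device behind the pinning lemma of \citet{Montanari08}. Related channel comparisons appear in \citet{Kunisky21}, for likelihood ratios against a simple null, and in \citet{TP23}, for one-dimensional Poisson and Gaussian mixtures. To our knowledge, Lemma~\ref{lem:key} and the two-sided risk comparisons above are new.

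\section{Proofs}

Throughout, we use that $R$ and $V$ are the suprema of the corresponding Bayes risks over priors (Lemma~\ref{lem:minimax} in Appendix~\ref{app:aux}).

\subsection{Properties of the order}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[\textup{(a)}] Suppose that for every prior $\pi$ there is a dense set of $f\in L_2(A_\pi)$ with the following property: some statistic of $\sB$ has, under every $\theta$, the same mean as $f$ and no larger variance. Then $\sA\preceq\sB$.
\item[\textup{(b)}] If $\sA\preceq\sB$ and $\sA'\preceq\sB'$, then $\sA\otimes\sA'\preceq\sB\otimes\sB'$.
\item[\textup{(c)}] If $\sA\preceq\sB$, then $V(\sB)\le V(\sA)$.
\item[\textup{(d)}] Let $\sA\preceq\sB$, and let $(U,\theta)$ take finitely many values. If $X\sim A_\theta$ and $Y\sim B_\theta$ given $(U,\theta)$, then $I(U;X)\le I(U;Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The right side of \eqref{eq:order} is the infimum of $\E(f(X)-g(\theta))^2$ over the dense set. Replacing $f$ by the corresponding statistic of $\sB$ preserves the bias and does not increase the variance.

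(b) Conditioning on an observation from a third experiment $\sC$ only changes the prior. Hence $\sA\otimes\sC\preceq\sB\otimes\sC$. Apply this twice.

(c) Sum \eqref{eq:order} over the coordinates of $\varphi$ and take the supremum over priors.

(d) Let $\pi$ be the law of $\theta$, and let $\pi'$ be its law given $U=u$. It suffices to show that $D(A_{\pi'}\Vert A_\pi)\le D(B_{\pi'}\Vert B_\pi)$. Put $\pi_s=\pi+s(\pi'-\pi)$ and $\psi_\sA(s)=D(A_{\pi_s}\Vert A_\pi)$. Since $dA_{\pi'}/dA_\pi$ is bounded, $\psi_\sA$ is continuous on $[0,1]$ and smooth on $[0,1)$, with $\psi_\sA(0)=\psi_\sA'(0)=0$. Writing $g_s=(\pi'-\pi)/\pi_s$, we have
\[
\psi_\sA''(s)=\int\frac{(dA_{\pi'}-dA_\pi)^2}{dA_{\pi_s}}=\Var g_s(\theta)-\E\Var\bigl(g_s(\theta)\mid X\bigr),
\]
where the right side is computed under the prior $\pi_s$. By \eqref{eq:order}, $\psi_\sA''\le\psi_\sB''$, and so $\psi_\sA(1)\le\psi_\sB(1)$.
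\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

Fix a prior $\pi$ and write $\rho(\theta,\theta')=\nrm{p(\theta)-p(\theta')}_\infty\le1$. Let $\theta\sim\pi$, let $Y_1,Y_2,\ldots$ be iid from $B_\theta$ given $\theta$, and put $Y^j=(Y_1,\dots,Y_j)$.

A \emph{guess at time $j$} is a random element $U$ of the support of $\pi$ that is conditionally independent of $(Y_{j+1},Y_{j+2},\ldots)$ given $(\theta,Y^j)$. Its \emph{error} is $\E\rho(\theta,U)$, and its \emph{cost} is $I(U;\theta\mid Y^j)$. A guess at time $j$ is also a guess at every later time.

\paragraph{Resampling.}
Let $U$ be a guess at time $i$. Draw $X\sim A_\theta$, independently of everything else given $\theta$. Using fresh randomness, draw $(\theta',U')$ from the conditional law of $(\theta,U)$ given $(X,Y^i)$. Then $U'$ is a guess at time $i$, and
\begin{equation}\label{eq:same}
(\theta',U',X,Y^i)\overset{d}{=}(\theta,U,X,Y^i).
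\end{equation}
For any estimator $\hat p(X)$, the triangle inequality and \eqref{eq:same} give
\[
\E\rho(\theta,\theta')\le\E\nrm{\hat p(X)-p(\theta)}_\infty+\E\nrm{\hat p(X)-p(\theta')}_\infty=2\,\E\nrm{\hat p(X)-p(\theta)}_\infty .
\]
Thus $\E\rho(\theta,\theta')\le2R(\sA)$. Using \eqref{eq:same} again,
\begin{equation}\label{eq:err}
\E\rho(\theta,U')\le\E\rho(\theta,\theta')+\E\rho(\theta',U')\le2R(\sA)+\E\rho(\theta,U).
\end{equation}
Since $U'$ and $\theta$ are independent given $(X,Y^i)$, data processing and \eqref{eq:same} give
\begin{equation}\label{eq:cost}
I(U';\theta\mid Y^i)\le I(U';X\mid Y^i)=I(U;X\mid Y^i)\le I(U;Y_{i+1}\mid Y^i).
\end{equation}
The last step is Lemma~\ref{lem:basic}(d), applied to the conditional law of $(U,\theta)$ given $Y^i$.

\paragraph{Choosing the time.}
Let $U$ be a guess at time $j$ with cost at most $c$. By the chain rule and data processing,
\[
\sum_{i=j}^{j+m}I(U;Y_{i+1}\mid Y^i)=I(U;Y_{j+1},\dots,Y_{j+m+1}\mid Y^j)\le I(U;\theta\mid Y^j)\le c .
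\]
So some deterministic $i\in\{j,\dots,j+m\}$ satisfies $I(U;Y_{i+1}\mid Y^i)\le c/(m+1)$. We resample at this time. By \eqref{eq:cost} the new guess has cost at most $c/(m+1)$, and by \eqref{eq:err} the error grows by at most $2R(\sA)$.

\paragraph{Iteration.}
Begin by resampling the guess $U=\theta$ at time $0$. By \eqref{eq:err} and the first two steps of \eqref{eq:cost}, the result has error at most $2R(\sA)$ and cost at most $I(\theta;X)\le\kappa(\sA)$. Now apply the previous paragraph $r$ times. We obtain a guess $U$ at a time $j\le rm$ with
\[
\E\rho(\theta,U)\le2(r+1)R(\sA),\qquad I(U;\theta\mid Y^j)\le\kappa(\sA)(m+1)^{-r}.
\]
Draw $\hat U$ from the conditional law of $U$ given $Y^j$, using fresh randomness. Then $p(\hat U)$ is an estimator in $\sB^{rm}$. The divergence of the law of $(\theta,Y^j,U)$ from that of $(\theta,Y^j,\hat U)$ is exactly $I(U;\theta\mid Y^j)$. Since $0\le\rho\le1$, Pinsker's inequality gives
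\[
\E\rho(\theta,\hat U)\le2(r+1)R(\sA)+\sqrt{\frac{\kappa(\sA)}{2(m+1)^r}} .
\]
Taking the supremum over $\pi$ proves the lemma.\qed

\subsection{Comparing samples with white noise}

Let $\sP_\lambda$ be the experiment in which one observes a Poisson point process of intensity $\lambda\nu$. Both $\sP_\lambda$ and $\sG_t$ make sense for finite measures $\mu$ and $\nu\le b\mu$.

\begin{lemma}\label{lem:sandwich}
\begin{enumerate}
\item[\textup{(a)}] For any family of finite measures $\nu\le b\mu$, we have $\sG_t\preceq\sP_{bt}$.
\item[\textup{(b)}] For any family of probability measures satisfying \eqref{eq:local}, we have $\sS_n\preceq\sG_{n/a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\lambda=bt$, and let $\Pi$ be the Poisson process. For bounded measurable $u$, define
\[
F_u=\exp\Bigl(Y(u)-\frac{\mu(u^2)}{2t}\Bigr),\qquad F'_u=\prod_{x\in\Pi}\Bigl(1+\frac{u(x)}\lambda\Bigr).
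\]
We use the Gaussian moment generating function and the identity $\E_\nu\prod_{x\in\Pi}(1+w(x))=e^{\lambda\nu(w)}$. They give $\E_\nu F_u=\E_\nu F'_u=e^{\nu(u)}$ and
\[
\E_\nu F_uF_v=e^{\nu(u)+\nu(v)+\mu(uv)/t},\qquad\E_\nu F'_uF'_v=e^{\nu(u)+\nu(v)+\nu(uv)/\lambda}.
\]
Consider finite sums $f=\sum_ic_iF_{u_i}$ and $f'=\sum_ic_iF'_{u_i}$, which have the same mean under every $\nu$. Let $M_{ij}=\mu(u_iu_j)/t$ and $M'_{ij}=\nu(u_iu_j)/\lambda$. Since $0\le\nu/\lambda\le\mu/t$, both $M'$ and $M-M'$ are positive semidefinite. By the Schur product theorem, so is the matrix with entries
\[
e^{M_{ij}}-e^{M'_{ij}}=e^{M'_{ij}}\sum_{k\ge1}\frac{(M_{ij}-M'_{ij})^k}{k!}.
\]
Its quadratic form at the vector $(c_ie^{\nu(u_i)})_i$ equals $\E_\nu f^2-\E_\nu f'^2$. Hence $f'$ has no larger variance than $f$.

It remains to check that such $f$ are dense in $L_2(Q)$, where $Q$ is a finite mixture of the Gaussian laws. Choose an orthonormal basis $(e_k)$ of $L_2(\mu)$ consisting of bounded functions, so that the observation is the sequence $(Y(e_k))_k$. Suppose that $g\in L_2(Q)$ is orthogonal to every $F_u$. Then every finite-dimensional marginal of the signed measure $g\,dQ$ has zero Laplace transform, and so $g=0$. Lemma~\ref{lem:basic}(a) now applies.

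(b) For a bounded function $f$ of one draw, consider the statistic $\mu(f)+Y(f-\mu(f))$ of $\sG_{1/a}$. Its mean is $\nu(f)$, and its variance is
\[
a\Var_\mu f\le a\,\mu\bigl((f-\nu(f))^2\bigr)\le\Var_\nu f .
\]
Hence $\sS_1\preceq\sG_{1/a}$, and $\sS_n\preceq(\sG_{1/a})^n$ by Lemma~\ref{lem:basic}(b). Finally, $(\sG_t)^n$ is equivalent to $\sG_{nt}$, because the average of the $n$ observations is sufficient.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:quad}}

Let $\Poi_\lambda(\sA)$ be the experiment consisting of $N_\lambda$ independent observations from $\sA$, where $N_\lambda$ is Poisson with mean $\lambda$. Then $\Poi_\lambda(\sA)^r$ is equivalent to $\Poi_{r\lambda}(\sA)$, and $\Poi_\lambda(\sS_1)$ is equivalent to $\sP_\lambda$. Since the losses are at most $1$,
\begin{equation}\label{eq:depoi}
R(\sA^k)\le R(\Poi_\lambda(\sA))+\P(N_\lambda>k),\qquad R(\Poi_\lambda(\sA))\le R(\sA^k)+\P(N_\lambda<k),
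\end{equation}
and the same holds for $V$. We will use the Chernoff bounds
\begin{equation}\label{eq:tails}
\P(N_\lambda>2\lambda)\le2^{-\lambda/2},\qquad\P(N_{2n}<n)\le e^{-n/4},\qquad\P(N_{(1-\eta)n}>n)\le e^{-\eta^2n/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking the law of the observation at $\nu=\mu$ as the reference measure, we get
\[
\kappa(\sG_{n/b})\le\frac n{2b}\sup_{\nu\in\cP}\int\Bigl(\frac{d\nu}{d\mu}-1\Bigr)^2d\mu\le\frac n2,\qquad\kappa(\sS_n)\le n\log b .
\]
By Lemma~\ref{lem:sandwich}(a), $\sG_{n/b}\preceq\sP_n$. Lemma~\ref{lem:key} with $m=1$, together with \eqref{eq:depoi} and \eqref{eq:tails}, gives
\[
R(\sS_{2rn})\le R(\sP_{rn})+2^{-rn/2}\le2(r+1)R(\sG_{n/b})+\tfrac12\sqrt{n2^{-r}}+2^{-rn/2}.
\]
This implies the first inequality. The second is Lemma~\ref{lem:key} with $m=1$, applied to $\sS_n\preceq\sG_{n/a}$.

For the last claim, note that both risks are non-increasing in the sample size. Apply Lemma~\ref{lem:key} to the same two pairs with $r=1$, and let $m\to\infty$. For every $n$ this gives $\lim_kR(\sS_k)\le4R(\sG_{n/b})$ and $\lim_tR(\sG_t)\le4R(\sS_n)$.
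\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
By Lemmas~\ref{lem:basic}(c) and~\ref{lem:sandwich}, we have $V(\sG_{n/a})\le V(\sS_n)$ and $V(\sP_{(1-\eta)n})\le V(\sG_{(1-\eta)n/b})$. Now use \eqref{eq:depoi} and \eqref{eq:tails}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inv}}

Fix a prior $\pi$ and a function $g$ with $\E g(\theta)=0$, and put $\pi'=(1+sg)\pi$ for small $s$. Then $dA_{\pi'}/dA_\pi=1+s\,\E[g(\theta)\mid X]$, and so
\[
h^2(A_\pi,A_{\pi'})=\frac{s^2}4\Var\E[g(\theta)\mid X]+o(s^2),\qquad s\to0 .
\]
The same expansion holds for $\sB$. The hypothesis therefore yields
\begin{equation}\label{eq:fisher}
\Var\E[g(\theta)\mid X]\le\beta\Var\E[g(\theta)\mid Y].
\end{equation}
Let $\sA[\delta]$ be the experiment that shows an observation from $\sA$ with probability $\delta$, and nothing otherwise. Passing from $\sA$ to $\sA[\delta]$ multiplies the variance of the posterior mean by $\delta$. By the law of total variance, \eqref{eq:fisher} says that $\sA[\delta]\preceq\sB[\beta\delta]$ for $\delta\le1/\beta$.

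Take $\delta=2n/k$ and form $k$-fold products, using Lemma~\ref{lem:basic}(b). The numbers of observations are now binomial, and they converge in total variation to Poisson variables as $k\to\infty$. Since $g$ is bounded on the support of the prior, \eqref{eq:order} passes to the limit. Thus
\[
\Poi_{2n}(\sA)\preceq\Poi_{2\beta n}(\sB).
\]
Mutual information is subadditive over conditionally independent observations, so the experiment on the left has capacity at most $2n\kappa(\sA)$. Lemma~\ref{lem:basic}(c) and Lemma~\ref{lem:key} with $m=1$ give
\[
V(\Poi_{2\beta n}(\sB))\le V(\Poi_{2n}(\sA)),\qquad
R(\Poi_{2\beta rn}(\sB))\le4r\,R(\Poi_{2n}(\sA))+\sqrt{\kappa(\sA)\,n2^{-r}} .
\]
By \eqref{eq:depoi} and \eqref{eq:tails}, each passage to a fixed sample size costs at most $e^{-n/4}$. This proves both claims.\qed

\subsection{Proof of Theorem~\ref{thm:prod}}

Using a Poisson number of the $n$ draws in each coordinate would incur errors that are not summable when $\sum_jq(j)=\infty$. We need the following finer simulation, which is proved in Appendix~\ref{app:pade}.

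\begin{lemma}\label{lem:pade}
Let $0<t\le n/25$. There is a Markov kernel that, for every $x\in(0,\frac12]$, maps $\operatorname{Binomial}(n,x)$ to a law within total variation distance $2x^{n/2}$ of $\operatorname{Poisson}(tx)$.
\end{lemma}

\paragraph{The two inequalities.}
Every function of one Bernoulli variable is affine, and $\theta(j)(1-\theta(j))\ge q(j)/4$. By Lemma~\ref{lem:basic}(a), an observation $N(\theta(j),q(j)/4)$ is less noisy than one $\operatorname{Bernoulli}(\theta(j))$ draw. Parts (b) and (c) of that lemma then give $V(\sG^q_{4n})\le V(\sS^q_n)$.

Now let $t=n/25$. Apply Lemma~\ref{lem:sandwich}(a) on the space $\{1,\dots,d\}$, with $\mu=q$, $\nu=\theta$ and $b=1$. It shows that independent $\operatorname{Poisson}(t\theta(j))$ counts have quadratic risk at most $V(\sG^q_t)$. By Lemma~\ref{lem:pade}, applied in each coordinate, these counts can be simulated from $\sS^q_n$ with total variation error at most $2\sum_jq(j)^{n/2}$. This proves the upper bound.

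If $n\ge8T(q)$, then $q(j)^{n/4}\le(j+1)^{-2}$. Also $q(j)^{n/4}\le2^{-n/4}$. Hence $\sum_jq(j)^{n/2}\le2^{-n/4}$.

\paragraph{The case $T(q)=\infty$.}
Put $k=n+1$. Then $\sum_jq(j)^k=\infty$, as observed by \citet{CK23}. Indeed, a finite sum would give $q(j)^k=O(1/j)$ by monotonicity, and hence $T(q)<\infty$.

For $c\in\{0,1\}$, let $\omega_c$ give mass $2^{1-k}\binom ki$ to the point $\frac12+\frac i{2k}$, for each $i\in\{0,\dots,k\}$ of parity $c$. Up to a constant factor, $\omega_0-\omega_1$ is a $k$th finite difference. So the two laws have the same moments up to order $n$, and different moments of order $k$. Let $\pi_c$ be the law of $\theta=(q(j)v_j)_{j\le d}$, where the $v_j$ are iid from $\omega_c$. The two priors have disjoint supports, and we set $\varphi=c$ on the support of $\pi_c$.

In $\sS^q_n$, the likelihood is a product over $j$ of polynomials of degree at most $n$ in $\theta(j)$. So the sample has the same law under $\pi_0$ and $\pi_1$, and the Bayes risk under $(\pi_0+\pi_1)/2$ equals $1/4$.

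In $\sG^q_t$, rescaling the observations gives $\tilde Y_j=\sigma_jv_j+Z_j$, with $\sigma_j^2=tq(j)$ and standard normal $Z_j$. Let $H_k$ be the Hermite polynomial satisfying $\E H_k(x+Z_1)=x^k$. Under $\pi_c$, the statistic
\[
\frac{\sum_{j\le d}\sigma_j^kH_k(\tilde Y_j)}{\sum_{j\le d}\sigma_j^{2k}}
\]
has mean $\int v^k\,d\omega_c$. Its variance is at most $C/\sum_{j\le d}\sigma_j^{2k}$, where $C=\sup_{|x|\le\sqrt t}\E H_k(x+Z_1)^2$, and this tends to $0$ as $d\to\infty$. Thresholding therefore gives a test whose average error tends to $0$ under both priors.

Let $\Theta$ consist of those points of the two supports at which this test errs with probability at most $\eps$. Then $V(\sG^q_t)\le\eps$ on $\Theta$. By Markov's inequality, $\Theta$ has mass $1-o(1)$ under both priors. Since the loss is at most $1$, we get $V(\sS^q_n)\ge1/4-o(1)\ge1/5$ for large $d$.\qed

\begin{thebibliography}{99}

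\bibitem[Bartl and Mendelson(2025)]{BM25}
D.~Bartl and S.~Mendelson. Uniform mean estimation via generic chaining. Preprint, 2025.

\bibitem[Blanchard et~al.(2024)]{BCK24}
M.~Blanchard, D.~Cohen and A.~Kontorovich. Correlated binomial process. In \emph{COLT}, 2024.

\bibitem[Blanchard and Vor\'a\v{c}ek(2024)]{BV24}
M.~Blanchard and V.~Vor\'a\v{c}ek. Tight bounds for local Glivenko-Cantelli. In \emph{ALT}, 2024.

\bibitem[Brown et~al.(2004)]{BCLZ04}
L.~D. Brown, A.~V. Carter, M.~G. Low and C.-H. Zhang. Equivalence theory for density estimation, Poisson processes and Gaussian white noise with drift. \emph{Ann. Statist.}, 32, 2004.

\bibitem[Brown and Zhang(1998)]{BZ98}
L.~D. Brown and C.-H. Zhang. Asymptotic nonequivalence of nonparametric experiments when the smoothness index is $1/2$. \emph{Ann. Statist.}, 26, 1998.

\bibitem[Carter(2002)]{Carter02}
A.~V. Carter. Deficiency distance between multinomial and multivariate normal experiments. \emph{Ann. Statist.}, 30, 2002.

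\bibitem[Cohen and Kontorovich(2023)]{CK23}
D.~Cohen and A.~Kontorovich. Local Glivenko-Cantelli. In \emph{COLT}, 2023. arXiv:2209.04054.

\bibitem[Cohen et~al.(2025)]{CKW25}
D.~Cohen, A.~Kontorovich and R.~Weiss. The empirical mean is minimax optimal for local Glivenko-Cantelli. In \emph{ICML}, 2025. arXiv:2410.02835.

\bibitem[Devale et~al.(2025)]{DDH25}
T.~Devale, P.~Devulapalli and S.~Hanneke. Uniform convergence beyond Glivenko-Cantelli. arXiv:2510.21506, 2025.

\bibitem[Donoho and Liu(1991)]{DL91}
D.~L. Donoho and R.~C. Liu. Geometrizing rates of convergence, II and III. \emph{Ann. Statist.}, 19, 1991.

\bibitem[Fan(1953)]{Fan53}
K.~Fan. Minimax theorems. \emph{Proc. Nat. Acad. Sci. USA}, 39, 1953.

\bibitem[H\'ajek(1972)]{Hajek72}
J.~H\'ajek. Local asymptotic minimax and admissibility in estimation. In \emph{Proc. Sixth Berkeley Symposium}, vol.~1, 1972.

\bibitem[K\"orner and Marton(1977)]{KM77}
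J.~K\"orner and K.~Marton. Comparison of two noisy channels. In \emph{Topics in Information Theory}. North-Holland, 1977.

\bibitem[Kunisky(2021)]{Kunisky21}
D.~Kunisky. Hypothesis testing with low-degree polynomials in the Morris class of exponential families. In \emph{COLT}, 2021.

\bibitem[Last and Penrose(2011)]{LP11}
G.~Last and M.~D. Penrose. Poisson process Fock space representation, chaos expansion and covariance inequalities. \emph{Probab. Theory Related Fields}, 150, 2011.

\bibitem[Le~Cam(1986)]{LeCam86}
L.~Le~Cam. \emph{Asymptotic Methods in Statistical Decision Theory}. Springer, 1986.

\bibitem[Makur and Polyanskiy(2018)]{MP18}
A.~Makur and Y.~Polyanskiy. Comparison of channels: criteria for domination by a symmetric channel. \emph{IEEE Trans. Inform. Theory}, 64, 2018.

\bibitem[Montanari(2008)]{Montanari08}
A.~Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommun.}, 19, 2008.

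\bibitem[Neykov(2022)]{Neykov22}
M.~Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. arXiv:2201.07329, 2022.

\bibitem[Nussbaum(1996)]{Nussbaum96}
M.~Nussbaum. Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Ann. Statist.}, 24, 1996.

\bibitem[Polyanskiy and Wu(2019)]{PW19}
Y.~Polyanskiy and Y.~Wu. Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616, 2019.

\bibitem[Shrotriya and Neykov(2022)]{SN22}
S.~Shrotriya and M.~Neykov. Revisiting Le Cam's equation: exact minimax rates over convex density classes. arXiv:2210.11436, 2022.

\bibitem[Teh and Polyanskiy(2023)]{TP23}
A.~Teh and Y.~Polyanskiy. Comparing Poisson and Gaussian channels. In \emph{ISIT}, 2023.

\bibitem[van Dijk(1997)]{vD97}
M.~van Dijk. On a special class of broadcast channels with confidential messages. \emph{IEEE Trans. Inform. Theory}, 43, 1997.

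\bibitem[Yang and Barron(1999)]{YB99}
Y.~Yang and A.~Barron. Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.}, 27, 1999.

\end{thebibliography}

\appendix

\section{Deferred proof of Lemma~\ref{lem:pade}}\label{app:pade}

Write $(m)_i=m(m-1)\cdots(m-i+1)$. For $0\le m\le n$, define a signed kernel $K(\cdot\mid m)$ by
\[
\sum_kK(k\mid m)z^k=\sum_{i=0}^m\frac{(m)_i}{(n)_i}\frac{t^i(z-1)^i}{i!}
=\frac1{n!}\int_0^\infty(u-t+tz)^m\,u^{n-m}e^{-u}\,du .
\]
The second equality follows from the binomial theorem. (It is the classical integral formula for Pad\'e numerators of the exponential function.) The middle expression shows that $\sum_kK(k\mid m)=1$ and $\sum_k|K(k\mid m)|\le e^{2t}$.

We claim that $K(\cdot\mid m)\ge0$ when $m\le n-t$. Put $w(u)=u^{n-m}e^{-u}$. Then $K(k\mid m)$ is a nonnegative multiple of $\int_0^\infty(u-t)^{m-k}w(u)\,du$. For $0<v<t$,
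\[
\log\frac{w(t+v)}{w(t-v)}=(n-m)\log\frac{t+v}{t-v}-2v\ge(n-m)\frac{2v}t-2v\ge0 .
\]
So the integral is nonnegative for odd as well as even $m-k$, which proves the claim.

Let $M\sim\operatorname{Binomial}(n,x)$. Since $\E(M)_i=(n)_ix^i$, the signed measure $\E K(\cdot\mid M)$ has generating function $\sum_{i\le n}(tx)^i(z-1)^i/i!$. Its $\ell_1$ distance from $\operatorname{Poisson}(tx)$ is therefore at most
\[
\sum_{i>n}\frac{(2tx)^i}{i!}\le x^n\sum_{i>n}\Bigl(\frac{2et}i\Bigr)^i\le x^n .
\]
To obtain a Markov kernel, we replace $K(\cdot\mid m)$ by the point mass at $0$ whenever $m>n-t$. Markov's inequality applied to $(x/10)^{n-M}$ gives $\P(M>n-t)\le(10/x)^t(1.1x)^n$. Hence the replacement changes $\E K(\cdot\mid M)$ in $\ell_1$ by at most
\[
2e^{2t}\,10^t\,1.1^n\,x^{n-t}\le2e^{0.27n}x^{0.96n}\le2x^{n/2},
\]
where we used $t\le n/25$, $x\le\frac12$ and $e^{0.27}\le2^{0.46}$. The total $\ell_1$ error is at most $3x^{n/2}$, and the total variation distance is half of that.\qed

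\section{Auxiliary results}\label{app:aux}

\begin{lemma}\label{lem:minimax}
For every experiment $\sA$, the risks $R(\sA)$ and $V(\sA)$ equal the suprema of the corresponding Bayes risks over finitely supported priors.
\end{lemma}

\begin{proof}
The losses are convex, so randomization does not help. Let $Q$ be a dominating probability measure. For $V$, the estimators form a bounded closed convex subset of the Hilbert space $L_2(Q;\ell_2)$. The same is true for $R$ once the $j$th coordinate is multiplied by $2^{-j}$. In both cases this set is weakly compact.

For each $\theta$, the risk is a convex function of the estimator. It is lower semicontinuous in norm, by Fatou's lemma along almost everywhere convergent subsequences, and hence also weakly. The average risk is thus convex and lower semicontinuous on a compact convex set of estimators, and affine in the prior. Under these conditions the infimum and the supremum may be exchanged \citep[Theorem~2]{Fan53}.
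\end{proof}

\end{document}
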